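\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{Universal Fluctuations in the Homogenization of Semilinear Equations with Critical Random Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

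\begin{abstract}
We study the ground state of a semilinear elliptic equation on the four dimensional lattice of mesh $\eps$. The nonlinearity is Gaussian, periodic in the unknown, and of the critical size $\beta\eps^{-2}$. The strength $\beta$ does not vanish with $\eps$. For every sufficiently small $\beta$, we prove that the homogenization error is of order $|\log\eps|^{-1/2}$ and that its limiting distribution is an explicit Gaussian field which depends neither on $\beta$ nor on the covariance of the potential. The value at a point is asymptotically Gaussian with variance $\frac1{36}\log|\log\eps|$. The corresponding upper bounds hold for every $\beta$. This establishes the behavior predicted for the Bragg glass at its critical dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview}
This paper concerns the random fluctuations of solutions to
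\begin{equation}\label{e.rpde}
-\Delta_\eps u^\eps+u^\eps+\frac{\beta}{\eps^2}\,V'_{x/\eps}(u^\eps)=g(x),\qquad x\in\eps\Z^4/\Z^4 .
\end{equation}
Here $\Delta_\eps$ is the nearest neighbor Laplacian, $\beta>0$ is fixed, and the $V_y$ are independent periodic Gaussian potentials. The basic example is the random phase sine-Gordon potential $V_y(z)=a_y\cos2\pi z+b_y\sin2\pi z$. The energy associated to \eqref{e.rpde} is not convex, and $u^\eps$ denotes its global minimizer, the ground state. The homogenized equation is
\begin{equation}\label{e.hpde}
-\Delta u+u=g\qquad\text{on }\mathbb{T}^4=\R^4/\Z^4 .
\end{equation}

Following \cite{FOP}, Bal and Jing \cite{BJ} found the limiting distribution of $u^\eps-u$ for semilinear equations with a convex energy and a random potential of order one, in dimensions two and three. They asked how the nonlinearity can be controlled when $d\ge4$. In their setting the error is, to leading order, a linear functional of the potential. This fails for \eqref{e.rpde}. In dimension four the factor $\eps^{-2}$ is critical: all scales between $\eps$ and $1$ interact, and the noise seen at large scales is itself produced by the nonlinearity.

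We determine this noise. If $\beta$ is smaller than a constant which is independent of $\eps$, then
\[
\sqrt{|\log\eps|}\,(u^\eps-u)\xrightarrow{\ \rm distribution\ }\frac{\sqrt2\,\pi}{3}\,(1-\Delta)^{-1}\dot W,
\qquad \Var u^\eps(x)\sim\frac1{36}\log|\log\eps| ,
\]
where $\dot W$ is a standard white noise. We also find the joint law for several source terms. The statistics of the potential do not appear in the limit. For comparison, freezing the argument of $V'$ in \eqref{e.rpde} gives an error of order $\beta$ and a pointwise variance of order $\beta^2|\log\eps|$.

In physics, \eqref{e.rpde} describes a periodic elastic medium pinned by impurities. Fisher \cite{F86} proposed that, near dimension four, the covariance $\Gamma$ of the effective force evolves with the logarithm $\theta$ of the scale according to the functional renormalization group equation
\begin{equation}\label{e.frg}
\partial_\theta\Gamma=-\tfrac12\,\partial_a^2\big(\Gamma(0)-\Gamma(a)\big)^2 .
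\end{equation}
The periodic case, known as the Bragg glass, was analyzed in \cite{K93,GL95}, and the iterated logarithm in dimension four was predicted in \cite{CGL}. The definition of $\Gamma$ that we use is taken from Le Doussal \cite{LD}.

The closest rigorous work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. For periodic potentials in a four dimensional box of side $L$ they prove $\E|u_x|\le C\log L$, and they list the identification of scaling limits as an open problem; see also \cite{DEP}. For linear equations with a critical potential in dimension four, Gaussian limits were obtained term by term by Gabriel and Rosati \cite{GR}, and for the full Green's function by Deng and Shen \cite{DS}. Those papers, like the work of Dunlap and Gu \cite{DG} on a nonlinear heat equation, take a coupling of order $|\log\eps|^{-1/2}$. Here the coupling is fixed. The result is therefore analogous to the theorems on Gaussian limits and logarithmic corrections for the $\varphi^4_4$ model \cite{BBS,ADC}.

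The proof uses no perturbation series. It has three main ingredients. First, the force acting on the ground state has a log-concave law, which is stable under changes of the elliptic operator. Consequently the energy depends on the potential in a cube essentially through one scalar parameter. Second, an entropy bound shows that, at most scales, the averaged force has small total variation when the source is increased. Combined with an integration by parts, this shows that the variance of the force at scale $r$ is $O(1/\log r)$, and that no part of it is hidden in fast oscillations with respect to the source. Third, every scaling limit solves \eqref{e.frg}, and an estimate of Aronson--B\'enilan type reduces the long time behavior of \eqref{e.frg} to one differential inequality.

Several tools are borrowed. The shift symmetry of the potential is classical and is central in \cite{LD,DEHP}. Conditioning on the potential outside a cube goes back to Aizenman and Wehr \cite{AW}. Kac--Rice formulas for this model appear in \cite{BBM}, and log-concavity of a one dimensional minimizer is studied in \cite{BW,ZZ}. We pass from log-concavity to concentration as in Maurey \cite{M91}.

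\medskip

Section \ref{s.prelim} contains the assumptions and the main theorems. Section \ref{s.ground} collects identities and uniform estimates for ground states. The size of the fluctuations is estimated in section \ref{s.quant}. We derive and analyze \eqref{e.frg} in section \ref{s.eff}, and prove the main theorems in section \ref{s.distr}. Section \ref{s.disc} discusses what remains open.

\section{Assumptions and Main Results}\label{s.prelim}

\subsection{Assumptions}
Let $\eps=1/N$ and $\Lambda=(\Z/N\Z)^4$.
\begin{itemize}
\item[{[A1]}] The $V_y$, $y\in\Lambda$, are independent centered stationary Gaussian processes on $\R$ with period one. Their common covariance $R$ is smooth and is normalized by $R''(0)=-1$.
\item[{[A2]}] The first harmonic is present: $\int_0^1R(z)\cos(2\pi z)\,dz>0$.
\end{itemize}
For $g\in C^\infty(\mathbb T^4)$, the ground state $u^\eps$ is the almost surely unique minimizer of
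\[
\sum_{x}\Big(\tfrac12|\nabla_\eps v|^2+\tfrac12v^2-gv+\beta\eps^{-2}V_{x/\eps}(v(x))\Big).
\]
We identify it with its trigonometric interpolant.

\medskip

\noindent{\bf Notations}. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean product and norm of lattice functions. The average of $v$ on a cube $B$ is $\ol v_B$, and $\E_B$ integrates the potentials $V_y$, $y\in B$, only. Constants depend on $R$, on an upper bound for $\beta$ and on fixed smooth functions, but not on $N$. Lengths are parametrized by a time:
\[
r(s)=e^{8\pi^2s},\qquad r(T)=N,\qquad\text{so that}\quad|\log\eps|=8\pi^2T .
\]

\subsection{Main results}
The first theorem bounds the size of the error for every strength of the potential.

\begin{theorem}\label{t.size}
Assume {\upshape[A1]}, and let $\beta>0$ and $\alpha>0$. Then
\[
\E\|u^\eps-u\|^2_{H^{-\alpha}(\mathbb T^4)}\le\frac{C_\alpha}{|\log\eps|},\qquad
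\limsup_{\eps\to0}\frac{\Var u^\eps(0)}{\log|\log\eps|}\le\frac1{36}.
\]
\end{theorem}

Let $C_*$ be the function of period one with $C_*(a)=1-6a(1-a)$ on $[0,1]$. It is positive definite.

\begin{theorem}\label{t.field}
Assume {\upshape[A1][A2]}. There is $\beta_0>0$, depending only on $R$, such that the following holds for every fixed $\beta\in(0,\beta_0]$. Let $g_1,\dots,g_k$ be smooth, and let $u_i^\eps$ and $u_i$ be the corresponding ground states and solutions of \eqref{e.hpde}. Then, for every $\alpha>0$,
\[
\Big(\sqrt{|\log\eps|}\,(u_i^\eps-u_i)\Big)_{i\le k}\xrightarrow{\ \rm distribution\ }\Big(\frac{\sqrt2\,\pi}{3}(1-\Delta)^{-1}\dot W_i\Big)_{i\le k}\quad\text{in }H^{-\alpha}(\mathbb T^4)^k ,
\]
where the $\dot W_i$ are centered and jointly Gaussian, with
\[
\E\,\dot W_i(y)\dot W_j(y')=C_*\big(u_i(y)-u_j(y)\big)\,\delta(y-y').
\]
\end{theorem}

\begin{theorem}\label{t.point}
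Under the assumptions of Theorem \ref{t.field}, $\Var u^\eps(0)\sim\frac1{36}\log|\log\eps|$, and
\[
\frac{6\,\big(u^\eps(0)-u(0)\big)}{\sqrt{\log|\log\eps|}}\xrightarrow{\ \rm distribution\ }\mathcal N(0,1).
\]
\end{theorem}

\begin{remark}
The function $C_*$ has a cusp at the origin, although the potential is smooth. Thus the limiting fluctuation is only H\"older continuous of order $\frac12$ in mean square as a function of the source. No linearization around the homogenized solution can produce this behavior.
\end{remark}

\section{Ground States and Uniform Estimates}\label{s.ground}

\subsection{Order, symmetry and integration by parts}
From now on we work on the lattice of mesh one. Let $D\subset\Lambda$, and let $A$ be the restriction to $D$ of $-\Delta+\lambda(x)$, with $\lambda\ge0$. We assume that $A$ is invertible and set $G=A^{-1}$. For a deterministic \emph{profile} $h\in\R^D$, let
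\begin{equation}\label{e.energy}
\cE(h)=\min_{v}\Big\{\tfrac12\langle v-h,A(v-h)\rangle+\beta\sum_{x\in D}V_x(v_x)\Big\}.
\end{equation}
Sources and boundary values are encoded in $Ah$. Let $u(h)$ be the minimizer and $\xi_x(h)=\beta V_x'(u_x(h))$ the force. Then $u=h-G\xi$, and $\nabla\cE=\xi$ wherever the minimizer is unique. By periodicity, $u(h+1)=u(h)+1$ and $\cE(h+1)=\cE(h)$.

We write $A_m=-\Delta+m^2$ on $\Lambda$, where $1/N\le m\le1$. Its Green's function satisfies $0\le G(x)\le C(1+|x|)^{-2}$ and $\sum_xG(x)^2\le C\log(2/m)$. The ground state of \eqref{e.rpde} is $u(h)$ with $m=1/N$ and $A_mh=\eps^2g(\eps\,\cdot)$.

\begin{lemma}\label{l.order}
For each $h$ the minimizer is almost surely unique, and $\E u(h)=h$. For each $h_0$, the family $(u(h_0+h)-h_0,\cE(h_0+h))_h$ has the same law as $(u(h),\cE(h))_h$. Almost surely, every minimizer for a source which is at most $Ah$ lies below $u(h)$, and symmetrically. In particular
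\begin{equation}\label{e.L1}
\E|u_x(h)-u_x(h')|\le\big(G|A(h-h')|\big)(x).
\end{equation}
\end{lemma}

\begin{proof}
The shifts $V_x\mapsto V_x(\cdot+h_{0,x})$ preserve the law of the potential, which gives the second claim. Up to a quadratic term, $\cE$ is concave in $h$. Hence the minimizer is unique for almost every $h$, and by the shift symmetry it is almost surely unique for every $h$. The reflection $z\mapsto-z$ gives $\E u(0)=0$. The functional $H$ in \eqref{e.energy} satisfies $H(v\vee v')+H(v\wedge v')\le H(v)+H(v')$. So if $v$ is a minimizer for a smaller source, then $v\vee u(h)$ is a minimizer for $Ah$ and equals $u(h)$. For \eqref{e.L1}, compare both states with the one whose source is $Ah\vee Ah'$.
\end{proof}

Set $\rho=-\beta^2R'$. This function is odd, periodic and $\beta^2$-Lipschitz.

\begin{lemma}\label{l.ibp}
Let $(\cE_j,u_j)$ and $(u',\xi')$ come from finitely many problems \eqref{e.energy} on $\Lambda$, with the same potential and possibly different operators. Let $\cF=\sum c_j\cE_j$, and let $\psi\in C^1(\R)$ have a bounded derivative. If $x\in B$, then
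\[
\E_B\big[\psi(\cF)\,\xi'_x\big]=\E_B\Big[\psi'(\cF)\sum_jc_j\,\rho(u_{j,x}-u'_x)\Big].
\]
\end{lemma}

\begin{proof}
Replace the minima by free energies at a positive temperature, and $\xi_x'$ by the Gibbs average of $\beta V_x'(v_x)$. Integrate by parts in $V_x$, using $\beta^2\,\E V_x'(z)V_x(z')=\rho(z'-z)$. The derivative of $\psi(\cF)$ gives the Gibbs average of the right hand side. The derivative of the Gibbs weight gives a multiple of the average of $\rho(0)-\rho(\wt v_x-v_x)$, where $v$ and $\wt v$ are independent samples of the same measure. This vanishes because $\rho$ is odd. Now let the temperature tend to zero, using uniqueness of the minimizers and dominated convergence.
\end{proof}

In particular $\E_B\xi_x=0$ for $x\in B$, and
\begin{equation}\label{e.deriv}
\frac d{d\vartheta}\E\rho\big(u_x(h+\vartheta\varphi)-u_x(h')\big)=\E\big[\langle\varphi,\xi(h+\vartheta\varphi)\rangle\,\xi_x(h')\big].
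\end{equation}

Let $U^s(y)$ and $\cE^s(y)$ be the ground state and the energy for the mass $m=1/r(s)$ and the constant profile $y\in\R$. Define
\[
\Phi_s(a)=\E\rho\big(U_0^s(a)-U_0^s(0)\big),\qquad\Gamma_s=\Phi_s' .
\]
By \eqref{e.deriv}, $\Gamma_s(a)$ is the covariance per unit volume of the total forces at the profiles $a$ and $0$. Hence $\Gamma_s$ is continuous, even and periodic, with mean zero and nonnegative Fourier coefficients. By \eqref{e.L1}, $|\Gamma_s|\le\beta^2$. For $0<b\le1$, a superscript $b$ denotes convolution with $b^{-1}(1-|a|/b)_+$, whose Fourier transform takes values in $[0,1]$. Put
\[
L_s(b)=\Gamma_s^b(0)=\frac2{b^2}\int_0^b\Phi_s(a)\,da .
\]
Then $|\Phi_s^b(a)|\le L_s(b)|a|$ and $L_s(1)=0$.

\subsection{Log-concavity of the force}

\begin{proposition}\label{p.lc}
The law of $\xi(h)$ does not depend on $h$, and it is symmetric and log-concave. Let $\xi^0,\xi^1$ be the forces for two operators $A^0,A^1$ on $D$, and let
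\[
\cD=\log\frac{\det(\frac12A^0+\frac12A^1)^2}{\det A^0\det A^1}.
\]
If $f$ is $1$-Lipschitz and $\mathsf m$ is a median of $f(\xi^0)$, then
\[
\|f(\xi^0)-\mathsf m\|_p\le C\beta\sqrt p,\qquad\|f(\xi^1)-\mathsf m\|_p\le C\beta\big(\sqrt p+\sqrt{\cD}\big).
\]
\end{proposition}

\begin{proof}
Let $H$ be the functional in \eqref{e.energy} for $h=0$. A point $v$ minimizes $H-\langle\nabla H(v),\cdot\rangle$ exactly when
\begin{equation}\label{e.contact}
\tfrac12\langle z,Az\rangle+\beta\sum_x\big(V_x(v_x+z_x)-V_x(v_x)-z_xV_x'(v_x)\big)\ge0\qquad\text{for all }z .
\end{equation}
Let $K_v$ be this event, $\pi$ a probability density on $\R^D$, and $\phi$ a bounded function. Apply the area formula to $\nabla H$ on the set of such $v$:
\[
\int\pi(u(Gf))\,\phi(\xi(Gf))\,df=\int\pi(v)\,\phi(\beta V'(v))\det\big(A+\beta V''(v)\big)\mathbf 1_{K_v}\,dv ,
\]
where $V''(v)$ is the diagonal matrix with entries $V_x''(v_x)$. Take expectations. Since $u(Gf)=Gf-G\xi$ and the law of $\xi$ does not depend on $f$, the left side becomes $\det A\cdot\E\phi(\xi)$. On the right we use stationarity in $v$. It follows that $\xi$ has the density
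\[
\frac{(2\pi\beta^2)^{-|D|/2}}{\det A}\,e^{-|\xi|^2/2\beta^2}\,\Theta(A,\xi),\qquad
\Theta(A,\xi)=\E\big[\det(A+\beta V''(0))\mathbf 1_{K_0}\,\big|\,\beta V'(0)=\xi\big].
\]
Under this conditioning, $V$ is the sum of a linear function of $\xi$ and a Gaussian process $\wt V$ whose law does not depend on $\xi$. The constraints \eqref{e.contact} are linear in $(A,\xi,\wt V)$, and the determinant is log-concave on the cone of nonnegative matrices. With finitely many constraints, and with the determinant extended by zero outside this cone, Pr\'ekopa's theorem on marginals \cite{P73} applies. Passing to the decreasing limit over rational $z$, we find that $\Theta$ is jointly log-concave in $(A,\xi)$.

Let $S_0,S_1$ be Borel sets at distance $d$. Apply the Pr\'ekopa--Leindler inequality to the functions $e^{-|\xi|^2/2\beta^2}\Theta(A^i,\xi)\mathbf 1_{S_i}$. By the parallelogram identity,
\[
\bP(\xi^0\in S_0)\,\bP(\xi^1\in S_1)\le\exp\big(\cD-d^2/4\beta^2\big).
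\]
Both estimates follow on taking level sets of $f$.
\end{proof}

If $A^1\ge A^0$ and $\nu_j$ are the eigenvalues of $(A^0)^{-1}(A^1-A^0)$, then
\begin{equation}\label{e.div}
\cD\le\sum_j\min\big(\nu_j^2,\log(1+\nu_j)\big).
\end{equation}
Proposition \ref{p.lc} shows that $u_x-h_x$ is sub-Gaussian on the scale $\sqrt{\log(2/m)}$ when $A\ge A_m$. By Borell's lemma \cite{B74}, it also gives $\|\langle\varphi,\xi\rangle\|_p\le Cp\|\langle\varphi,\xi\rangle\|_2$. We use these two facts without further comment.

\begin{lemma}\label{l.sand}
Suppose that two random configurations $v,v'$ minimize on $D$, given their own values on $\partial D$, the same functional with mass $m$ and a deterministic source. Suppose that $\|\max_{\partial D}(|v|+|v'|)\|_p\le C_pM$ for all $p$, where $M^2\ge\log(2/m)$. Then
\[
\|v_x-v_x'\|_p\le C_pM\,P_x^{1/4p},
\]
where $P$ solves $A_mP=0$ in $D$ and $P=1$ on $\partial D$.
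\end{lemma}

\begin{proof}
For $K\ge M$, let $Y^K\ge0$ be the difference at $x$ of the minimizers with boundary values $K$ and $-K$. Then $\E Y^K=2KP_x$ and $\|Y^K\|_q\le C_qK$ for all $q$. Hence $\E(Y^K)^{2p}\le C_pK^{2p}P_x^{1/2}$. When the boundary values are at most $K$ in modulus, $|v_x-v'_x|\le Y^K$. Sum over dyadic values of $K$ and use the Cauchy--Schwarz inequality.
\end{proof}

We have $P_x\le Ce^{-cm\operatorname{dist}(x,\partial D)}$. If $D$ is the complement of a cube of side $\ell\le1/m$ centered at the origin, then also $P_x\le C\ell^2/|x|^2$.

\section{Quantitative Estimates of the Homogenization Error}\label{s.quant}

\subsection{The variance of the force at a given scale}
Fix a smooth radial function $0\le\chi\le1$, not identically zero, supported in the ball of radius $1/8$. Let $\chi_s=\chi(\cdot/r(s))$. For the operator $A_m$, define
\[
e_m(s)=\frac{\E\langle\chi_s,\xi\rangle^2}{|\chi_s|^2},\qquad
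\gamma(t)=\max\Big(\frac1t,\ \sup\Big\{e_m(s):t\le s\le T,\ \frac1N\le m\le\frac s{r(s)}\Big\}\Big).
\]
Proposition \ref{p.lc} gives $e_m(s)\le C$. The goal of this section is to prove $\gamma(t)\le C/t$.

Small masses can be ignored, because
\begin{equation}\label{e.transfer}
\big|e_m(s)^{1/2}-e_{m'}(s)^{1/2}\big|\le Cs^{-3/2}\qquad\text{if }\ \frac1N\le m\le m'=\frac1{s\,r(s)} .
\end{equation}
Indeed, \eqref{e.div} gives $\cD\le C(m'N)^4\log(2/m')$ for the pair $A_m,A_{m'}$. We then apply Proposition \ref{p.lc} to the function $|\chi_s*\xi|/(N^2|\chi_s|)$, whose Lipschitz constant is at most $Cr(s)^2/N^2$.

In the rest of this section, $t\le T$ is large and $\gamma=\gamma(t/4)$. We write $X\prec Y$, with $Y$ deterministic, if $\|X\|_p\le C_{p,\kappa}t^\kappa Y$ for all $p<\infty$ and $\kappa>0$. This relation is preserved by products, by conditional expectations, and by maxima over $t^C$ variables which satisfy it uniformly.

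The spectral density of $\xi$ is bounded by a constant. If $s\ge t/4$ and $mr(s)\le s$, then the spectral measure gives mass at most $C\gamma r(s)^{-4}$ to the ball $|k|\le1/r(s)$. We sum over dyadic shells of frequencies, using the first bound for $|k|\ge1/r(t/4)$. For nested cubes $B'\subset B''$ with sides $r(t/3)\le\ell'\le\ell''\le1/m$, and for $v=u(h)-h$, this gives
\begin{equation}\label{e.bands}
\|\ol v_{B'}-\ol v_{B''}\|_p\le C_p\sqrt{\gamma\log(2\ell''/\ell')},\qquad
\|\ol v_{B'}\|_p\le C_p\sqrt{\gamma\log(2/m\ell')} .
\end{equation}
In the same way, if $\varphi$ is a smooth bump function at a scale $r(t/3)\le\ell'\le t/(3m)$, then
\begin{equation}\label{e.force}
\|\langle\varphi,\xi\rangle\|_p\le C_p\sqrt\gamma\,\ell'^2 .
\end{equation}

Next we express the variance through monotone perturbations of the source. Let $t'\in[t/2,t]$. A \emph{probe at time $t'$} is a triple $(m,h,a)$ of one of the following two kinds.
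\begin{itemize}
\item \emph{Constant}: $m=1/r(t')$, $h=1$ and $t^{-20}\le a\le1$.
\item \emph{Local}: $1/t\le mr(t')\le t$, $a=t^{-20}$, and $h$ is one of the two functions $h^\pm=G(A_m\varphi)_\pm$. Here $\varphi$ is a smooth bump function at scale $r(t')$, or a smooth function of $x/N$ if $t'=T$.
\end{itemize}
In both cases $0\le h\le C$ and $0\le A_mh\le Ct^2m^2$. The value of the probe at $x$ is
\[
q_x=a^{-1}\,\E\rho\big(u_x(ah)-u_x(0)\big).
\]
For a constant probe it equals $\Phi_{t'}(a)/a$. For local probes, with $r=r(t')$, we claim that
\begin{equation}\label{e.probe}
\E\langle\varphi,\xi\rangle^2=\sum_x\varphi_x\big(q_x(h^+)-q_x(h^-)\big)+O(t^{-2}r^4).
\end{equation}
Since $\varphi=h^+-h^-$, it suffices by \eqref{e.deriv} to bound $\E[\langle h,\xi(\vartheta h)-\xi(0)\rangle\langle\varphi,\xi(0)\rangle]$ for $h=h^\pm$ and $\vartheta\le a$. The first factor equals $-\langle A_mh,Z-\vartheta h\rangle$, where $Z=u(\vartheta h)-u(0)\ge0$. We have $\E Z_x\le C\vartheta$ and $\|Z_x\|_3\le C\sqrt t$, so $\|Z_x\|_2\le C\vartheta^{1/4}\sqrt t$. Moreover $\sum_xA_mh\le Ct^2r^2$ and $\|\langle\varphi,\xi\rangle\|_2\le Cr^2$. This proves \eqref{e.probe}.

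\subsection{Dependence of the energy on the potential in a cube}
Let $s\in[t/2,t]$. Let $\ell=\ell(s)$ be the smallest power of two which is at least $r(s)\log^2s$, and let $B$ be a cube of side $\ell$. A pair $(m,h)$ is called \emph{regular} at time $s$ if
\[
m\ge1/r(2t),\qquad\sup|h|\le C,\qquad m^2+\sup|A_mh|\le e^{-\sqrt t}\ell^{-2}.
\]
Then $|\nabla h|\le Ce^{-\sqrt t/2}/\ell$. A probe at time $t'$ gives regular pairs at all times $s\le t'-\sqrt t$.

Let $\chi_B\ge0$ be a smooth bump function supported in the middle half of $B$, with $\sum\chi_B=\ell^4$. Write $[f]_B=\ell^{-4}\langle\chi_B,f\rangle$. For any ground state on $\Lambda$, set
\[
\wt\cE=\ell^{-2}(\cE-\E_B\cE),\qquad X=\ell^{-2}\langle\chi_B,\xi\rangle .
\]
For $U^s(y)$, we denote these two quantities by $\cV(y)$ and $X^s(y)$. They are periodic in $y$. By Lemma \ref{l.ibp}, any two ground states satisfy
\begin{equation}\label{e.J}
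\E_B[\wt\cE X']=\E_B[\rho(u-u')]_B .
\end{equation}
For a regular pair, let $w$ be $\E_B\ol u_B$, rounded down to $t^{-1}\Z$ and truncated at $\pm t$. It does not depend on the potential in $B$, and it is nondecreasing in the source.

\begin{lemma}\label{l.local}
For regular pairs, and uniformly in $y\in\R$, the following estimates hold.
\begin{itemize}
\item[(i)] $\|X\|_p+\|X^s(y)\|_p+\|\cV'(y)\|_p\le C_p\sqrt\gamma$, $\ |\Gamma_s|\le C\gamma$, $\ \wt\cE\prec1$ and $w-\ol u_B\prec\sqrt\gamma$.
\item[(ii)] $\wt\cE-\cV(w)\prec\gamma$.
\item[(iii)] $\E_B[\cV(y)X]-\Phi_s(y-w)\prec\gamma^{3/2}$ and $\E_B[\rho(u-u')]_B-\Phi_s(w-w')\prec\gamma^{3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu=1/r(s)$, so that $\mu\ell\asymp\log^2t$. Every ground state below is $\prec t$ uniformly on $3B$. Hence Lemma \ref{l.sand} applies with $M=t^2$.

(i) The bounds on $X$ and $X^s$ are \eqref{e.force}. We have $\cV'=\ell^{-2}(1-\E_B)\sum_x\xi_x$. Split the sum with a smooth cutoff $\varphi$ which equals one on $2B$. The inner part is bounded by \eqref{e.force}. The outer part is $-\langle A_\mu(1-\varphi),U^s(y)-y\rangle$, and $|A_\mu(1-\varphi)|\le C\mu^2$. Resample the potential in $B$ and apply Lemma \ref{l.sand} outside $B$. This shows that the outer part contributes $\prec t^{-10}$. By \eqref{e.J}, $\Phi_s(y)=\E[\cV(y)X^s(0)]$, which gives the bound on $\Gamma_s$. The bound $\wt\cE\prec1$ is Gaussian concentration.

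Let $B''$ be the cube concentric with $B$ of side about $\ell e^{\log^2t}$. By \eqref{e.bands}, $\ol u_B-\ol u_{B''}\prec\sqrt\gamma$. By Lemma \ref{l.sand}, $(1-\E_B)\ol u_{B''}\prec t^{-10}$. Together these give $w-\ol u_B\prec\sqrt\gamma$.

(ii) Let $|y|\le t$ be deterministic and put $\lambda=\mu^2-m^2$. Add to the functional of $(m,h)$ the term
\[
\sum_{x\in3B}\Big(\frac\lambda2(v_x-y)^2+\big((A_mh)_x-m^2y\big)v_x\Big).
\]
Let $\cE^y$ be the new minimum, $v^y$ the minimizer and $h^y$ its mean. The new operator is $A'=A_m+\lambda\mathbf 1_{3B}$, with inverse $G'$, and the new force is $\xi^y$. On $3B$ the new functional coincides with that of $U^s(y)$. Hence $v^y_x-U^s_x(y)\prec t^{-10}$ for $x\in B$, by Lemma \ref{l.sand}. The Gaussian Poincar\'e inequality in $L^p$, applied to the potential in $B$, then gives
\begin{equation}\label{e.locE}
\ell^{-2}(1-\E_B)\cE^y-\cV(y)\prec t^{-10}.
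\end{equation}
Let $\|\cdot\|$ be the normalized $\ell^2$ norm on $3B$. Using each minimizer as a competitor for the other problem, we get
\begin{equation}\label{e.squeeze}
\frac\lambda2|3B|\,\|v^y-y\|^2\le\cE^y-\cE\le\frac\lambda2|3B|\,\|u-y\|^2 ,
\end{equation}
up to errors $\prec t^{-10}\ell^2$ which come from the linear term.

Tile $3B$ by dyadic cubes of side about $t^{-20}\ell$. Let $\Pi$ be the averaging operator on these cubes and $Q=1-\Pi$. We have $\nabla G^2\nabla^*\le G$, and the operator $\mathbf 1_{3B}G\mathbf 1_{3B}$ has norm at most $C\ell^2$. With the Poincar\'e inequality on the small cubes, this yields
\begin{equation}\label{e.QG}
\|QG\zeta\|\le Ct^{-20}|\zeta| .
\end{equation}
By \eqref{e.div}, the pair $A_m,A'$ satisfies $\cD\le C\lambda^2\ell^4\log\ell\prec t$. So Proposition \ref{p.lc} provides a deterministic number $\mathsf m\le C\sqrt t$ such that both $\|QG\xi\|-\mathsf m$ and $\|QG\xi^y\|-\mathsf m$ are $\prec t^{-19}$. Since $G-G'=\lambda G\mathbf 1_{3B}G'$, \eqref{e.QG} also gives $\|Q(G-G')\xi^y\|\prec t^{-19}$. Furthermore $A_m(h^y-h)$ is supported in $3B$ and is $O(t\mu^2)$, so $\|Qh\|+\|Qh^y\|\prec t^{-19}$. Therefore
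\[
\|Qu\|^2-\mathsf m^2\prec t^{-18},\qquad\|Qv^y\|^2-\mathsf m^2\prec t^{-18}.
\]

All of these bounds hold simultaneously for the polynomially many values that $w$ can take. We may therefore put $y=w$. Then $\|v^w-w\|^2\ge\|Qv^w\|^2$ and $\|u-w\|^2=\|Qu\|^2+\|\Pi u-w\|^2$. The last term is $\prec\gamma$, by \eqref{e.bands} and (i). Since $\lambda|3B|\prec\ell^2$, \eqref{e.squeeze} shows that $\cE^w-\cE$ equals a deterministic constant up to an error $\prec\gamma\ell^2$. Apply $1-\E_B$ and use \eqref{e.locE}.

(iii) We use \eqref{e.J}, the oddness of $\rho$, and (i) and (ii). Up to errors $\prec\gamma^{3/2}$,
\[
\E_B[\cV(y)X]=-\E_B[\wt\cE X^s(y)]\approx-\E_B[\cV(w)X^s(y)]=\E_B\big[\rho(U^s(y)-U^s(w))\big]_B .
\]
Resample the potential outside $B$ and apply Lemma \ref{l.sand} in $B$. For deterministic $y$ and $w$, this shows that the last expression differs from its mean $\Phi_s(y-w)$ by $\prec t^{-10}$. Taking the maximum over the values of $w$ proves the first claim. The second follows from the first, because $\E_B[\rho(u-u')]_B=\E_B[\wt\cE X']\approx\E_B[\cV(w)X']$.
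\end{proof}

For later use, we record a consequence of (i) and (iii). For two regular profiles,
\begin{equation}\label{e.markov}
\E[\rho(u-u')]_B=\E\Phi_s(\ol u_B-\ol u{}'_B)+O(t^\kappa\gamma^{3/2}).
\end{equation}
Here and below, $\kappa>0$ is arbitrarily small, and constants may depend on it.

\subsection{Total variation of the force}
Fix a probe $(m,h,a)$ at time $t'$, and an interval $I\subset[t/2,t'-\sqrt t]$ with $|I|\ge1$. Let $n=\lceil1/a\rceil$ and $u_i=u(iah)$ for $0\le i\le n$. These states increase with $i$. Let $\mathbf B$ be a cube of side $\ell(t'-\sqrt t)$ containing a given point $x$. The symbol $\Av$ denotes the expectation, followed by the average over $s\in I$ and over the cubes $B$ of side $\ell(s)$ which tile $\mathbf B$. For each such cube, set
\[
\TV=\sum_{i<n}|X_{i+1}-X_i|,\qquad P=1+\ol{(u_n-u_0)}_B .
\]
Then $\Av P\le C$ and $P\prec\sqrt t$. For a constant probe, periodicity gives $P\le3$.

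\begin{lemma}\label{l.tv}
For any nonnegative random variables $S=S(s,B)$,
\[
\Av[S\cdot\TV]\le C\Big(\Av[S^2P]\,\frac{\log(2/a)}{|I|}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Choose a uniformly distributed point of $\mathbf B$. Let $p_{i,j}\ge0$ be the average of $Z_i=u_{i+1}-u_i$ over the dyadic subcube of side $2^j$ which contains this point. It is a reverse martingale in $j$. The entropy $\mathcal H_j=\E\sum_ip_{i,j}\log p_{i,j}$ is at least $-C\log(2/a)$, by Jensen's inequality. It is at most $C$ for a constant probe and at most $C\log t$ for a local one. So the increments $\pi_j=\mathcal H_{j-1}-\mathcal H_j$ satisfy $\sum_j\pi_j\le C\log(2/a)$. Since $p_{i,j-1}\le16p_{i,j}$,
\[
\pi_j\ge c\,\E\sum_i\frac{(p_{i,j-1}-p_{i,j})^2}{p_{i,j}} .
\]

Let $B$ have side $\ell=2^j$. By the equation, $X_{i+1}-X_i=-\ell^{-2}\langle A_m\chi_B,Z_i-ah\rangle$. By regularity, the terms containing $m^2$ or $h$ contribute at most $Ce^{-\sqrt t}P$ to $\TV$. The function $\ell^2\Delta\chi_B$ has mean zero, and its dyadic martingale differences at depth $l$ are $O(2^{-l})$. Therefore $\ell^{-2}|\langle\Delta\chi_B,Z_i\rangle|$ is bounded by the average over $B$ of
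\[
C\sum_{l\ge0}2^{-l}\,|p_{i,j-l-1}-p_{i,j-l}| .
\]
Sum over $i$ and apply the Cauchy--Schwarz inequality with the weights $p_{i,j-l}$. The conclusion follows, since the average of $\pi_{j-l}$ over $s\in I$ is at most $C\log(2/a)/|I|$.
\end{proof}

The next proposition is the central estimate of the paper. It expresses the response to a very small perturbation through the covariance smoothed at a much larger scale $b$. Let $W_i=w_{i+1}-w_i\ge0$.

\begin{proposition}\label{p.main}
We have $|q_x|\le Ct^\kappa|I|^{-1/2}$. Moreover, for $1/t\le b\le1$,
\begin{equation}\label{e.main}
\Big|q_x-\frac1{na}\Av\sum_{i<n}\Phi_s^b(W_i)\Big|\le\mathcal R:=K\Big(\frac{\gamma\,b\log(2/a)}{|I|}\Big)^{1/2}+Ct^\kappa\gamma\Big(\frac{\sqrt\gamma}b+\frac1{\sqrt{|I|}}\Big),
\end{equation}
where $K=C$ for constant probes and $K=Ct^\kappa$ for local ones. In particular,
\begin{equation}\label{e.upper}
|q_x|\le\frac{h(x)}{|I|}\int_IL_s(b)\,ds+C\mathcal R .
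\end{equation}
\end{proposition}

\begin{proof}
By translation invariance and \eqref{e.L1}, $q_x$ varies by $O(e^{-\sqrt t})$ on $\mathbf B$. The shift symmetry and \eqref{e.J} then give, up to such an error,
\[
na\,q_x=\Av\sum_{i<n}[\rho(u_{i+1}-u_i)]_B=\Av\sum_{i<n}\wt\cE_{i+1}(X_i-X_{i+1}).
\]
We used that $\E_B[\wt\cE_{i+1}X_{i+1}]=0$. The first claim follows from Lemma \ref{l.tv} and $\wt\cE_i\prec1$.

Now replace $\wt\cE_{i+1}$ by $\cV^b(w_{i+1})$. We have $\max_i|\wt\cE_i-\cV(w_i)|\prec\gamma$, and
\[
\sup_y|\cV(y)-\cV^b(y)|^2\le Cb\int_0^1|\cV'(y)|^2\,dy .
\]
By Lemmas \ref{l.local} and \ref{l.tv}, the resulting error is at most $\mathcal R$.

Let $\eta_i(y)=\E_B[\cV(y)X_i]-\Phi_s(y-w_i)$. By Lemma \ref{l.local}(iii), its norm in $L^p([0,1],dy)$ is $\prec\gamma^{3/2}$ for every $p$. Taking $p$ large, we obtain
\[
\max_i\sup_y|\eta_i^b|\prec\gamma^{3/2},\qquad\max_i\sup_y|(\eta_i^b)'|\prec\gamma^{3/2}/b .
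\]
The $w_i$ do not depend on the potential in $B$, and $\Phi_s^b(0)=0$. Hence
\[
\sum_{i<n}\E_B\big[\cV^b(w_{i+1})(X_i-X_{i+1})\big]=\sum_{i<n}\Phi_s^b(W_i)+\sum_{i<n}\big(\eta_i^b(w_{i+1})-\eta_i^b(w_i)\big)+\eta_0^b(w_0)-\eta_n^b(w_n).
\]
Since $\E\sum W_i=na\,h(x)+O(1/t)$, the terms containing $\eta$ contribute $O(t^\kappa\gamma^{3/2}/b)$. This proves \eqref{e.main}. Finally, \eqref{e.upper} follows from $|\Phi_s^b(W)|\le L_s(b)W$ and $L_s(b)\le C\gamma$.
\end{proof}

\subsection{Decay of the variance}

\begin{proposition}\label{p.decay}
We have $\gamma(t)\le C/t$. Moreover, let $\delta\in(0,1]$, let $t$ be large depending on $\delta$, and put $J=[t-\sqrt\delta\,t/100,\,t]$. Then every probe at time $t$ satisfies
\begin{equation}\label{e.NA}
|q_x|\le\frac{h(x)}{|J|}\int_JL_s(\delta)\,ds+\frac{C\delta^{1/5}}t .
\end{equation}
The same bound, with $h(x)=1$, holds for $L_t(b)$ whenever $1/t\le b\le1$.
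\end{proposition}

\begin{proof}
By \eqref{e.transfer} and \eqref{e.probe}, a bound on the probes gives a bound on $\gamma(t)$. The first claim of Proposition \ref{p.main}, with $|I|\asymp t$, gives $\gamma(t)\le Ct^{-1/2+\kappa}$. Next take $b=1$ in \eqref{e.upper} and recall that $L_s(1)=0$. This shows that $\gamma(t)\le Ct^{-\nu}$, with $\nu\le1$, implies
\[
\gamma(t)\le Ct^\kappa\big(t^{-(1+\nu)/2}+t^{-3\nu/2}\big).
\]
After finitely many iterations, we obtain $\gamma(t)\le Ct^{-1+\kappa}$.

To remove the factor $t^\kappa$, we use a sequence of smoothing scales. Let $b_0=\delta$ and $b_{j+1}=b_j^2/2$. Stop at the first index $j_*$ with $b_{j_*}\le t^{-1/25}$, so that $b_{j_*}\ge t^{-1/10}$. For $t'\in[3t/4,t]$, let $I_j(t')$ be the interval of length $\sqrt{b_j}\,t/100$ which ends at $t'-\sqrt t$.

The number $L_{t'}(b')$ is the average of $\Phi_{t'}(a)/a$ with respect to the measure $2a\,da/b'^2$ on $[0,b']$. For $b'\ge1/t$, the values $a<t^{-20}$ are negligible. Applying \eqref{e.upper} to constant probes, we find for $j<j_*$ that
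\[
L_{t'}(b_{j+1})\le\frac1{|I_j|}\int_{I_j(t')}L_s(b_j)\,ds+C\sqrt{\gamma/t}\;b_j^{1/5}.
\]
Here we used $b_j^{1/4}\log^{1/2}(2/b_j)\le Cb_j^{1/5}$, and the fact that the second term of $\mathcal R$ is $O(t^{-1.3})$. For an arbitrary probe at time $t$, we apply \eqref{e.upper} with $b=b_{j_*}$ and $I=I_{j_*}(t)$. The error has the same form, because $t^\kappa b_{j_*}^{1/4}\le b_{j_*}^{1/5}$ for small $\kappa$.

Compose these inequalities. The errors add up to $C\sqrt{\gamma/t}\,\delta^{1/5}$. The last window has the length of $J$, and is shifted from $J$ by at most $C\delta t$. For $\delta=1$ the main term vanishes, and we obtain
\[
t\,\gamma(t)\le C\big(t\,\gamma(t/4)\big)^{1/2}.
\]
Therefore $t\gamma(t)$ is bounded. For general $\delta$, the shift of the last window costs at most $C\gamma\sqrt\delta$. This gives \eqref{e.NA}. The bound on $L_t(b)$ follows by averaging over $a$.
\end{proof}

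We end this section with a formula which sums the contributions of the scales. For the operator $A_m$ and constant profiles, let
\[
c_s(a)=|\chi_s|^{-2}\,\E\big[\langle\chi_s,\xi(a)\rangle\langle\chi_s,\xi(0)\rangle\big].
\]
Since $\chi$ is radial, the Fourier transform on $\R^4$ satisfies $\int_\R|\hat\chi_s(k)|^2\|\chi_s\|_{L^2}^{-2}\,ds=|k|^{-4}$. Restrict this integral to an interval, and compare it with the multiplier of $G^2$ or of its average over a cube. The relative error decays geometrically in the dyadic shells away from the two ends of the range of frequencies. The spectral bounds used for \eqref{e.bands} therefore give
\begin{equation}\label{e.sumvar}
\Var u_0=\int_0^Te_{1/N}(s)\,ds+O(1)\qquad\text{for }m=1/N .
\end{equation}
For $m=1/r(t)$, $s\in[t/2,t-\sqrt t]$ and a cube $B$ of side $\ell(s)$, they give
\begin{equation}\label{e.sumcov}
\operatorname{Cov}\big(\ol u_B(a),\ol u_B(0)\big)=\int_s^tc_{s'}(a)\,ds'+O\Big(\frac{\log t}t\Big).
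\end{equation}

\section{The Effective Equation}\label{s.eff}

\subsection{Scaling limits}
Consider a sequence of parameters $(\beta,N,t_*)$ with $\beta$ bounded, $t_*\le T$ and $t_*\to\infty$. For $\theta\in(0,1]$, the functions $t_*\Phi_{\theta t_*}$ are Lipschitz with constant $C/\theta$. Let $0<\tau\le\theta$ and $\theta+\tau\le1$. Take the mass $1/r((\theta+\tau)t_*)$ and a cube $B$ of side $\ell(\theta t_*)$, and define
\[
Y_a=\ol u_B(a)-\ol u_B(0)-a .
\]
By \eqref{e.bands} and \eqref{e.markov},
\begin{equation}\label{e.scheme}
t_*\Phi_{(\theta+\tau)t_*}(a)=\E\,t_*\Phi_{\theta t_*}(a+Y_a)+o(1),\qquad\E Y_a=0,\qquad\|Y_a\|_p\le C_p\sqrt{\tau/\theta}.
\end{equation}
So, along a subsequence, $t_*\Phi_{\theta t_*}$ converges locally uniformly to a function $\ol\Phi_\theta$ which is H\"older continuous of order $\frac12$ in $\theta$. We call it a \emph{scaling limit}. Its derivative $\ol\Gamma_\theta$ has nonnegative summable Fourier coefficients $\mu_\theta(k)$, with $\mu_\theta(0)=0$. Define
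\[
\ol e(\theta)=\ol\Gamma_\theta(0),\qquad D_\theta=\ol e(\theta)-\ol\Gamma_\theta,\qquad\ol L_\theta(b)=\ol\Gamma{}^b_\theta(0),\qquad\omega_\theta(\delta)=\sup_{|a|\le\delta}D_\theta(a).
\]
In this subsection, constants may depend on a compact interval $J_0\subset(0,1]$ which contains $\theta$.

Pass to the limit in the bound on $L_t(b)$ in Proposition \ref{p.decay}, let $b\to0$, and integrate in $\theta$. This gives $\int_{J_0}(\ol e-\ol L(\delta))\,d\theta\le C\delta^{1/5}$. By positivity of the Fourier coefficients,
\[
\omega_\theta(\delta^2)\le C\big(\ol e(\theta)-\ol L_\theta(\delta)+\delta\big),\qquad|\ol\Gamma_\theta(a+z)-\ol\Gamma_\theta(a)|\le C\sqrt{D_\theta(z)} .
\]
In particular,
\begin{equation}\label{e.mod}
\int_{J_0}\omega_\theta(\delta)\,d\theta\le C\delta^{1/10}.
\end{equation}

\begin{lemma}\label{l.var}
Let $\theta$ be a Lebesgue point of $\ol e$ from the left, and let $t\le T$ satisfy $t/t_*\to\theta$. If $m$ and $\varphi$ are as in a local probe at time $t$, then
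\[
t_*\,\E\langle\varphi,\xi\rangle^2/|\varphi|^2\to\ol e(\theta).
\]
Also $t_*e_m(t)\to\ol e(\theta)$ for all masses $m\le1/r(t)$.
\end{lemma}

\begin{proof}
Apply \eqref{e.main} with $b=t^{-1/10}$, and with the interval $I$ of length $t^{0.95}$ which ends at $t-\sqrt t$. Then $\mathcal R=o(1/t)$. Uniformly in $s\in I$, Proposition \ref{p.decay} gives $\limsup t_*L_s(b)\le\ol e(\theta)$. The Fourier coefficients of $t_*\Gamma_s^b$ are nonnegative, they converge to $\mu_\theta(k)$, and their sum is $t_*L_s(b)$. By Scheff\'e's lemma, $t_*\Gamma_s^b\to\ol\Gamma_\theta$ uniformly.

Next, group the $W_i$ into blocks of about $d/a$ consecutive terms, where $d=t^{-1/40}$. By \eqref{e.bands}, the sum over a block has second moment $O(d^2)$. Hence $\Av\sum W_i^2\le Cd\to0$. Since $\Av\sum W_i=na\,h(x)+o(1)$, we conclude that $t_*q_x-\ol e(\theta)h(x)\to0$, uniformly in $x$. The claims now follow from \eqref{e.probe} and \eqref{e.transfer}.
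\end{proof}

\begin{proposition}\label{p.frg}
Every scaling limit satisfies, for $0<\theta_1<\theta_2\le1$ and $a\in\R$,
\begin{equation}\label{e.weak}
\int_0^a\big(\ol\Phi_{\theta_2}-\ol\Phi_{\theta_1}\big)=-\frac12\int_{\theta_1}^{\theta_2}D_\theta(a)^2\,d\theta .
\end{equation}
In particular, $\ol\Gamma$ solves \eqref{e.frg} in the sense of distributions.
\end{proposition}

\begin{proof}
Call a bounded function of $(\theta,\tau)$ \emph{small} if the integral of its modulus over $J_0$ is $O(\tau^c)$ for some $c>0$. Square roots of small functions are small, and so are their averages over $[\theta,\theta+\tau]$. By \eqref{e.mod}, $\omega_\theta(\tau^c)$ is small. Below, errors which vanish along the sequence for fixed $\tau$ are omitted.

\emph{Step 1: the variance of $Y_a$.} Let $s=\theta't_*$, where $\theta'\in(\theta,\theta+\tau)$ is a Lebesgue point. Put $\vartheta=\tau^{1/4}$ and
\[
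F(y)=\frac{\sqrt{t_*}}{|\chi_s|}\langle\chi_s,\xi(y)\rangle,\qquad
F^\vartheta(y)=\frac{\sqrt{t_*}}{|\chi_s|}\,\frac{\cE(y+\vartheta\chi_s)-\cE(y)}\vartheta .
\]
Use Lemma \ref{l.ibp}, and then \eqref{e.markov} on cubes much smaller than $r(s)$. The averages over these cubes fluctuate by $O(\sqrt\tau)$. Therefore
\[
\E[F^\vartheta(a)F(0)]=\ol\Gamma_{\theta'}(a)+O\big(\omega_{\theta'}(\vartheta)^{1/2}+\sqrt\tau/\vartheta\big).
\]
The variable $F^\vartheta(y)$ is an average of variables with the law of $F(0)$. Hence
\begin{equation}\label{e.proj}
\E(F-F^\vartheta)^2\le2\,\E F^2-2\,\E[FF^\vartheta].
\end{equation}
By Lemma \ref{l.var}, $\E F^2\to\ol\Gamma_{\theta'}(0)$. It follows that $t_*c_s(a)-\ol\Gamma_{\theta'}(a)$ is bounded, uniformly in $a$, by a small function of $(\theta',\tau)$. We can compare $\ol\Gamma_{\theta'}$ with $\ol\Gamma_\theta$ by smoothing both at scale $\vartheta$ and using the H\"older continuity of $\ol\Phi$ in $\theta$. Then \eqref{e.sumcov} shows that
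\begin{equation}\label{e.varY}
\sup_a\big|(2\tau)^{-1}\E Y_a^2-D_\theta(a)\big|\quad\text{is small.}
\end{equation}

\emph{Step 2: a bound on the variation of $\ol\Gamma$.} Let $b=1/n$. Consider the constant probe at time $t=\theta t_*$ with amplitude $b$, and take $I=[t/2,t-\sqrt t]$. Let $\Delta_b^2$ be the centered second difference with step $b$. By \eqref{e.J},
\[
\sum_{i<n}|\Delta_b^2\Phi_t(y-ib)|\le\Av\big[|\wt\cE(y+b)-\wt\cE(y)|\cdot\TV\big].
\]
Shifting the potential by $b$ permutes the $X_i$ cyclically, and so leaves $\TV$ unchanged. The right side therefore equals
\[
b\,\Av\Big[\sum_{j<n}|\wt\cE(y+jb+b)-\wt\cE(y+jb)|\cdot\TV\Big].
\]
By Lemma \ref{l.local}(ii), the sum is at most $2\int_0^1|\cV'|$, up to an error $\prec\gamma$. Lemma \ref{l.tv} then bounds the whole expression by $Cb\sqrt{\log(2/b)}/t$. Since $(\Gamma^b)'=b^{-2}\Delta_b^2\Phi$, integration over $y\in[0,b]$ gives
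\begin{equation}\label{e.BV}
\int_0^1\big|(\ol\Gamma{}_\theta^b)'\big|\le C\sqrt{\log(2/b)} .
\end{equation}

\emph{Step 3: Taylor expansion.} Take $b\asymp\tau^2$. In \eqref{e.scheme} we may replace $t_*\Phi_{\theta t_*}$ by $\ol\Phi{}_\theta^b$, at a cost $O(\tau^2)$. Let $\mathsf k(x,y)=|y-x|$ if $x$ lies between $0$ and $y$, and $\mathsf k(x,y)=0$ otherwise. For a smooth periodic function $\zeta$, Taylor's formula gives
\[
\int_0^1\zeta(a)\,\E\big[\ol\Phi{}^b_\theta(a+Y_a)-\ol\Phi{}^b_\theta(a)\big]\,da=\int_0^1(\ol\Gamma{}^b_\theta)'(z)\int_\R\zeta(a)\,\E\,\mathsf k(z-a,Y_a)\,da\,dz .
\]
The function $\mathsf k$ is $1$-Lipschitz in $y$, it vanishes for $|x|>|y|$, and $\int\mathsf k(x,y)\,dx=y^2/2$. Also, $Y_a-Y_z$ has the law of $Y_{a-z}$. Replace $\zeta(a)$ and $Y_a$ by $\zeta(z)$ and $Y_z$. By the moment bounds in \eqref{e.scheme}, the inner integral equals
\[
\tfrac12\zeta(z)\,\E Y_z^2+O\Big(\sqrt\tau\sup_{|x|\le\tau^{1/3}}\|Y_x\|_2+\tau^{4/3}\Big).
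\]
By \eqref{e.varY}, this is $\tau\zeta(z)D^b_\theta(z)$ up to $\tau$ times a small function. Now $D_\theta^b(\ol\Gamma{}^b_\theta)'=-\frac12((D_\theta^b)^2)'$. With \eqref{e.BV} we obtain
\[
\frac1\tau\int_0^1\zeta\,\big(\ol\Phi_{\theta+\tau}-\ol\Phi_\theta\big)=\frac12\int_0^1\zeta'D_\theta^2+\sqrt{\log(1/\tau)}\times(\text{small}).
\]
Integrate in $\theta$ and let $\tau\to0$. This gives $\partial_\theta\ol\Phi=-\frac12\partial_aD^2$. Since $D_\theta$ is continuous and $D_\theta(0)=0$, \eqref{e.weak} follows.
\end{proof}

\subsection{Convergence to the fixed point}
Let $x(\theta)=\theta\,\ol e(\theta)$. The first estimate in the next lemma is of Aronson--B\'enilan type \cite{AB}.

\begin{lemma}\label{l.ode}
Every scaling limit satisfies $\ol\Gamma{}_\theta''\le1/(3\theta)$ and $|\ol\Gamma{}'_\theta|\le1/(3\theta)$. The function $x$ is locally Lipschitz on $(0,1]$, it is at most $1/36$, and
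\begin{equation}\label{e.ode}
\theta\,x'\ge16\Big(\frac1{36}-x\Big)\Big(x-\frac1{144}\Big)\qquad\text{almost everywhere.}
\end{equation}
If $x(\theta)=1/36$, then $\ol\Gamma_\theta=C_*/(36\theta)$.
\end{lemma}

\begin{proof}
Dividing \eqref{e.weak} by $a^2$ and letting $a\to0$, we see that $\ol e$ is nonincreasing. Fix $\theta_0>0$ and write $p=2\pi k$. In Fourier variables, the equation reads
\begin{equation}\label{e.duh}
\mu_\theta(k)=e^{-p^2\int_{\theta_0}^\theta\ol e}\mu_{\theta_0}(k)+\frac{p^2}2\int_{\theta_0}^\theta e^{-p^2\int_{\theta'}^\theta\ol e}\,(\mu_{\theta'}*\mu_{\theta'})(k)\,d\theta' .
\end{equation}
Choose smooth, uniformly bounded functions $e_n\ge\ol e+1/n$ which converge to $\ol e$ in $L^1(\theta_0,1)$. In \eqref{e.duh}, replace $\ol e$ by $e_n$ and truncate the initial datum to $|k|\le n$. The Picard iterates starting from zero increase, and they are dominated by $\mu$. Their limit defines a function $\Gamma^{(n)}$ with $D^{(n)}:=e_n-\Gamma^{(n)}\ge1/n$. It is a bounded weak solution of the uniformly parabolic equation
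\[
\partial_\theta\Gamma^{(n)}=\partial_a\big(D^{(n)}\partial_a\Gamma^{(n)}\big)
\]
with smooth data, and is therefore smooth; see \cite{V07}. The function $q=\partial_a^2\Gamma^{(n)}$ satisfies
\[
\partial_\theta q=D^{(n)}q''-4(\partial_a\Gamma^{(n)})q'-3q^2 .
\]
By the maximum principle, $q\le1/(3(\theta-\theta_0))$. Let $\Phi^{(n)}$ be the odd primitive of $\Gamma^{(n)}$. Then
\[
\frac d{d\theta}\int_0^1(\Phi^{(n)}-\ol\Phi)^2=\int_0^1(D^{(n)}+D)(D^{(n)}-D)\big(e_n-\ol e-(D^{(n)}-D)\big)\le C|e_n-\ol e| .
\]
So $\Phi^{(n)}\to\ol\Phi$. Letting $\theta_0\to0$ gives the bound on $\ol\Gamma{}''$, and periodicity gives the bound on $\ol\Gamma{}'$.

Thus $\nu=D_\theta''+1/(3\theta)$ is a finite nonnegative measure on $(0,1)$, symmetric about $\frac12$, and the slope $\sigma=D_\theta'(0^+)\ge0$ exists. Divide \eqref{e.weak} by $a^2$ once more. Dominated convergence gives $\ol e{}'=-\sigma^2$. Since $D_\theta$ vanishes at $0$ and $1$, and $\ol\Gamma_\theta$ has mean zero,
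\[
\ol e=\int_0^1D_\theta=\frac1{36\theta}-\int\frac{z(1-z)}2\,\nu(dz),\qquad\sigma=\frac1{6\theta}-\frac12\int\nu(dz).
\]
Hence $x\le1/36$. Equality forces $\nu=0$, that is, $D_\theta(a)=a(1-a)/(6\theta)$ on $[0,1]$. Since $z(1-z)\le1/4$, the two identities give $\theta\sigma\le\frac1{18}+4x$. Therefore
\[
\theta x'=x-\theta^2\sigma^2\ge x-\Big(\frac1{18}+4x\Big)^2,
\]
which is \eqref{e.ode}.
\end{proof}

In particular $\ol e$ is continuous, so Lemma \ref{l.var} applies at every $\theta\in(0,1]$. Moreover, \eqref{e.ode} shows that a scaling limit with $x\ge1/72$ on $(0,1)$ has $x\equiv1/36$. To see this, integrate the inequality from an initial time which tends to zero.

\begin{proposition}\label{p.fixed}
Assume {\upshape[A1][A2]}. There is $\beta_0>0$ such that, for every fixed $\beta\le\beta_0$, the only scaling limit is $\ol\Gamma_\theta=C_*/(36\theta)$.
\end{proposition}

\begin{proof}
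Let $O(s)=sL_s(10^{-3})$. By Lemma \ref{l.ode}, the limit of $O(\theta t_*)$ lies between $x(\theta)-\frac1{3000}$ and $x(\theta)$.

Consider first a sequence with $\beta\to0$ and $\beta^2t_*\to\vartheta\in(0,\infty)$. We have
\[
\E|U^s_0(a)-U^s_0(0)-a|\le C\beta\sqrt{1+s}.
\]
Hence $\ol\Phi_\theta\to-\vartheta R'$ as $\theta\to0$. Also $\ol e\le\vartheta$. In the time variable $\vartheta\theta$, the function $\ol\Gamma/\vartheta$ solves \eqref{e.frg} on $(0,\vartheta]$ with initial datum $-R''$. This rescaling leaves $x$ unchanged. We use the new variables for the rest of this paragraph. Suppose that $x\le1/100$ on an interval $[1,\theta]$. Then \eqref{e.duh} and [A2] give $\mu_\theta(1)\ge c\,\theta^{-4\pi^2/100}$. On the other hand, $\mu_\theta(1)\le\ol e(\theta)\le1/(36\theta)$. So $\theta$ is bounded in terms of $R$. Since $1/100>1/144$, \eqref{e.ode} now provides a number $\vartheta_*$, depending only on $R$, such that $x\ge1/50$ at all times in $[\vartheta_*,\vartheta]$.

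We claim that, for all small $\beta$ and all $N$,
\begin{equation}\label{e.trap}
O(s)>1/72\qquad\text{for }\vartheta_*\beta^{-2}\le s\le T .
\end{equation}
Otherwise there is a sequence with $\beta\to0$ along which \eqref{e.trap} fails. Let $t_*$ be a time at which it fails, within distance one of the infimum of such times. Take a scaling limit. If $\beta^2t_*$ is bounded along a subsequence, the preceding paragraph gives $x(1)\ge1/50$. If $\beta^2t_*\to\infty$, then $x\ge1/72$ on $(0,1)$, and hence $x(1)=1/36$. Both conclusions contradict $O(t_*)\le1/72$.

For a fixed small $\beta$, \eqref{e.trap} shows that every scaling limit has $x\ge1/72$. Hence $x\equiv1/36$, and Lemma \ref{l.ode} identifies the limit.
\end{proof}

\section{Limiting Distributions of the Homogenization Error}\label{s.distr}

In this section $m=1/N$. The profile $h$ with $A_mh=\eps^2g(\eps\,\cdot)$ differs from $u(\eps\,\cdot)$ by $O(\eps^2)$.

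\begin{proof}[Proof of Theorem \ref{t.size}]
We have $u(h)-h=-G\xi$. Consider the Fourier modes of the unit torus with frequency of order $2^j$. By Proposition \ref{p.decay} and the spectral bounds of section \ref{s.quant}, they contribute at most $C2^{-2\alpha j}/(1+|\log\eps|-j\log2)$ to $\E\|u^\eps-u\|^2_{H^{-\alpha}}$, for $2^j\le N$. The sum over $j$ is $O(1/|\log\eps|)$.

Lemmas \ref{l.var} and \ref{l.ode} apply to every sequence of parameters. They give $s\,e_{1/N}(s)\le1/36+o(1)$ as $s\to\infty$, uniformly in $N$. The second claim now follows from \eqref{e.sumvar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.field}]
Tightness follows from Theorem \ref{t.size}, applied with a smaller $\alpha$. Let $h_i$ be the profile of $g_i$. Let $\varphi_i$ be smooth functions on $\mathbb T^4$, viewed also as functions of $x/N$. For a smooth test function $\phi$,
\[
\eps^4\langle\phi,u(h)-h\rangle=-\eps^2\langle(1-\Delta_\eps)^{-1}\phi,\xi(h)\rangle .
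\]
Since $|\log\eps|=8\pi^2T$, it suffices to prove that
\[
F=\sum_iF_i,\qquad F_i=\sqrt T\,\eps^2\langle\varphi_i,\xi(h_i)\rangle,
\]
converges in distribution to a centered Gaussian variable with variance
\[
\Sigma=\frac1{36}\sum_{i,j}\int_{\mathbb T^4}\varphi_i\varphi_j\,C_*(u_i-u_j).
\]
For $\vartheta>0$, let $F_j^\vartheta=\sqrt T\eps^2\vartheta^{-1}(\cE(h_j+\vartheta\varphi_j)-\cE(h_j))$ and $F^\vartheta=\sum F_j^\vartheta$. Let $\psi$ be smooth with bounded first and second derivatives. Lemma \ref{l.ibp} gives
\[
\E[\psi(F_j^\vartheta)F_i]=\frac{T\eps^4}\vartheta\sum_x\varphi_i(x)\,\E\big[\psi'(F_j^\vartheta)\,f^{ij}_x\big],
\]
where
\[
f^{ij}=\rho\big(u(h_j+\vartheta\varphi_j)-u(h_i)\big)-\rho\big(u(h_j)-u(h_i)\big).
\]
The same formula holds with $F^\vartheta$ in place of $F_j^\vartheta$ and $\sum_jf^{ij}$ in place of $f^{ij}$.

Take $t=t_*=T$ and $s=T-\sqrt T$. Up to a negligible error, we may replace $f_x^{ij}$ by $[f^{ij}]_B$, where $B$ is a cube of side $\ell(s)$ centered at $x$. By Gaussian concentration,
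\[
\|(1-\E_B)F_j^\vartheta\|_2\le C\sqrt T\,\eps^2\ell(s)^2/\vartheta ,
\]
which is smaller than any negative power of $T$. We may therefore replace $[f^{ij}]_B$ by its conditional expectation $\E_B[f^{ij}]_B$. By \eqref{e.bands}, the average over $B$ of each ground state differs from its profile by $o(1)$ in $L^2$. Lemma \ref{l.local}(iii) and Proposition \ref{p.fixed} now show that
\[
T\,\E_B[f^{ij}]_B-\big(\ol\Phi_1(u_j-u_i+\vartheta\varphi_j)-\ol\Phi_1(u_j-u_i)\big)(\eps x)\to0
\]
in $L^1$, uniformly in $x$. Here $\ol\Phi{}_1'=C_*/36$.

Take $\psi(z)=z$ and $i=j$. Then $\E[F_i^\vartheta F_i]\to\frac1{36}\int\varphi_i^2$, as $\eps\to0$ and then $\vartheta\to0$. By Lemma \ref{l.var}, $\E F_i^2$ has the same limit. As in \eqref{e.proj}, it follows that $\|F-F^\vartheta\|_2\to0$ in this order of limits. For general $\psi$, we deduce that
\[
\E[\psi(F)F]-\Sigma\,\E\psi'(F)\to0 .
\]
The variables $F$ are bounded in $L^2$. Taking $\psi(z)=e^{i\lambda z}$ shows that every limit point has the characteristic function $e^{-\Sigma\lambda^2/2}$.
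\end{proof}

\begin{proof}[Proof of Theorem \ref{t.point}]
By Lemma \ref{l.var} and Proposition \ref{p.fixed}, $s\,e_{1/N}(s)\to1/36$ as $s\to\infty$, uniformly in $N$. The asymptotics of the variance follows from \eqref{e.sumvar}.

By the shift symmetry, we may take $h=0$. Choose a uniformly distributed point in a cube whose side $2^{j_*}$ is comparable to $N$. Let $\mathsf u_j$ be the average of $u(0)$ over the dyadic subcube of side $2^j$ containing this point. Then $\mathsf u_0$ has the law of $u_0(0)$, and $(\mathsf u_j)$ is a reverse martingale. Let $j_k=2^k+\lceil2^{k/2}\rceil$, and define $\Delta_k=\mathsf u_{j_k}-\mathsf u_{2^{k+1}}$ for those $k\ge2$ with $2^{k+1}\le j_*$.

By \eqref{e.bands} and Proposition \ref{p.decay}, $\|\Delta_k\|_3\le C$. The variances of the omitted increments $\mathsf u_{2^k}-\mathsf u_{j_k}$ are $O(2^{-k/2})$. Hence $\mathsf u_0-\sum_k\Delta_k$ is bounded in $L^2$. By orthogonality, $\sum_k\Var\Delta_k\sim\frac1{36}\log T$. The number of terms in this sum is $O(\log T)$.

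Let $B$ be a dyadic cube of side $2^{j_k}$. The variables $\Delta_{k'}$ with $k'\ge k$ are constant on $B$. The average over $B$ of $\exp(i\lambda\sum_{k'<k}\Delta_{k'})$ is a function of $\xi$. By the argument for \eqref{e.QG}, its Lipschitz constant is at most $C|\lambda|2^{-2^{k/2}}$. By Proposition \ref{p.lc}, it differs from its mean by the same amount in $L^1$, and this mean does not depend on $B$. Summing over $k$, we obtain
\[
\E\exp\Big(i\lambda\sum_k\Delta_k\Big)=\prod_k\E\exp(i\lambda\Delta_k)+O(|\lambda|).
\]
Take $\lambda$ of order $(\log T)^{-1/2}$. Lyapunov's central limit theorem completes the proof.
\end{proof}

\section{Further Discussions}\label{s.disc}

\subsection{Strong potentials}
The smallness of $\beta$ is used only in Proposition \ref{p.fixed}. For every $\beta$, the variance of the force at scale $r$ is $O(1/\log r)$, and every scaling limit solves \eqref{e.frg}. Equation \eqref{e.frg} also has self-similar solutions of period $1/k$, for which $x=1/(36k^2)$. These must occur when the potential itself has period $1/k$. To extend Theorems \ref{t.field} and \ref{t.point} to all $\beta$, one has to show that the first harmonic is not lost at the first few scales, where the coupling is strong. We have not proved this.

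\subsection{Potentials which are not periodic}
The first claim of Proposition \ref{p.main}, for local probes, does not use periodicity. Neither do \eqref{e.transfer}, \eqref{e.probe} and \eqref{e.sumvar}. For every smooth stationary Gaussian potential and every $\beta$, they give $\gamma(t)\le Ct^{-1/2+\kappa}$, and hence
\[
\|u^\eps(0)-u(0)\|_2\le C_\kappa|\log\eps|^{1/4+\kappa}\qquad\text{for all }\kappa>0 .
\]
For short range potentials, the upper bound of \cite{DEHP} in a box has exponent $1$, and the prediction of \cite{F86} is $0.2083\ldots$. Reaching that value would require a description of the long time behavior of \eqref{e.frg} on the line.

\subsection{Further studies}
The lattice makes the shift symmetry exact, and the Gaussian law enters through Lemma \ref{l.ibp} and Proposition \ref{p.lc}. It would be interesting to remove either assumption. Systems of equations are a more serious challenge, since the order structure of Lemma \ref{l.order} is then lost.

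\end{document}
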